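\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\newcommand{\Ep}{\mathbf E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\tV}{\widetilde V}

\title{Products of independent reflections on compact groups\\ and universality of the sine kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Haar measure of a classical compact group is the law of a product of independent, uniformly oriented reflections. We prove that its local eigenvalue statistics are universal among products of such factors. Consider a random walk on $U(n)$, $O(n)$ or $\USp(n)$ whose steps are nondegenerate perturbations of the identity of bounded rank. Their law is otherwise arbitrary and may be finitely supported. After a time polynomial in $n$ and in the relaxation time of the fourth moments, the eigenvalues near any fixed point of the bulk converge to the sine process, and the characteristic polynomial has the same local limit as under the Haar measure. For mean-field walks $n^{1+\varepsilon}$ steps suffice, and the exponent $1$ is optimal.
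\end{abstract}

\section{Introduction}

Throughout, $G$ is one of the groups $U(n)$, $O(n)$, $\USp(n)$ ($n$ even), acting on $\CC^n$. A reflection is a unitary matrix $g$ such that $g-1$ has rank at most one.

Following \cite{BHNY}, Bourgade, Nikeghbali and Rouault \cite{BNR} generate the Haar measure of $G$ as a product of independent reflections (quaternionic ones for $\USp(n)$), just as a uniform permutation is generated by transpositions. By sampling each factor they obtain a unitary Ewens measure. Its eigenvalues are governed by a pure Fisher--Hartwig weight and, in the limit, by a hypergeometric deformation of the sine kernel. These computations depend on the exact law of the factors, as the classical computations for the GUE depend on Gaussian entries. It is natural to ask for the analogue of universality for Wigner matrices.

\medskip
\textbf{Question 1.} Does the sine kernel still appear when the factors have an arbitrary law?
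\medskip

Some condition is needed, since transpositions are reflections and the spectrum of a permutation is a union of regular polygons. We shall see that it is enough to look at \emph{fourth moments}: if those of the walk relax to their Haar values at rate $\gamma$, then the sine kernel appears after $(n/\gamma)^{O(1)}$ steps. This holds for all nondegenerate laws of bounded rank, from any starting matrix, at a fixed point of the circle. No density, invariance or independence of coordinates is assumed. The criterion recalls Larsen's alternative \cite{Katz}, in which fourth moments single out the classical groups among infinite monodromy groups.

The results known to us on random walks on $G$ concern special laws. Conjugation invariant walks are treated by characters \cite{Ros,Porod}. Kac's walk is treated through its continuous angles, and its mixing time is now known to be of order $n^2$ \cite{PS,Liu,Jiang}. For finitely supported steps convergence in total variation never occurs. The universality theory for Hermitian matrices \cite{EY,BH} does not cover these products.

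\medskip
\textbf{Question 2.} How many factors are needed?
\medskip

After $o(n)$ steps almost all eigenvalues are still equal to $1$. We show that $n^{1+\varepsilon}$ steps are enough if $\gamma\ge n^{-1-o(1)}$ and no direction is moved at a rate above $n^{-1+o(1)}$. Examples are reflections in random sign vectors, and rotations by $\pm\pi/4$ in random coordinate planes. This is a counterpart of Schramm's theorem \cite{Schramm} that the long cycles of a product of transpositions reach equilibrium in linear time. It cannot be deduced from mixing: in the second example the product takes only $\exp(n^{1+\varepsilon+o(1)})$ values, in a group of dimension of order $n^2$. For Kac's walk, early equilibration of a limited number of columns is studied in \cite{PSV}.

\medskip
\textbf{Question 3.} What replaces the invariance of the Haar measure?
\medskip

Our main new tool is that \emph{every} vector, transported by the walk, looks Gaussian at most times. This applies to the eigenvectors, however they depend on the steps. A step inserted at a random time therefore acts locally on the spectrum like a product of uniformly oriented reflections, that is, like the bead chain of Najnudel and Vir\'ag \cite{NV}. The weight of \cite{BNR} then plays a second role: a reflection whose nontrivial eigenvalue has a suitable pure Fisher--Hartwig law gives an exactly solvable chain.

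Several ideas are borrowed. The scheme of a local law followed by a solvable relaxation comes from \cite{Joh,EY}, and the use of characteristics from \cite{HL,AL}. Backhausz and Szegedy \cite{BS} obtained Gaussian eigenvectors on regular graphs by counting. Our counting combines Maurey's sampling argument \cite{Pisier} with an energy decrement as in \cite{FK}. Ratios of characteristic polynomials are handled through the Giambelli compatibility of \cite{BOS}.

The paper is organized as follows. Section \ref{sec:main} contains the universality theorem (Theorem \ref{main}) and its applications. In Section \ref{sec:gauss} we prove that all vectors become Gaussian (Proposition \ref{gauss}), and in Section \ref{sec:local} we deduce a local law (Proposition \ref{local}). Section \ref{sec:sine} solves the Fisher--Hartwig chain (Proposition \ref{relax}) and ends the proof. The standard inequalities (A1)--(A6) are stated in the Appendix.

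\section{Random walks with steps of bounded rank}\label{sec:main}

\subsection{The universality theorem}

We write $|\cdot|$ for the Euclidean and Hilbert--Schmidt norms and $\|\cdot\|$ for the operator norm. Let $g,g_1,g_2,\dots$ be independent with law $\mu$ on $G$, and put $W_s=g_s\cdots g_1$ and $\bar g=\E g$. We fix $r\ge1$ and $\sigma>0$ and assume that
\begin{equation}\label{H}
\operatorname{rank}(g-1)\le r\ \text{ a.s.},\qquad \E|g-\bar g|^2\ge\sigma .
\end{equation}
Let $\Pi_g$ be the orthogonal projection on the range of $g-1$. Let $\rho$ be the fourth tensor power of the sum of the defining representation and its conjugate. Set
\[
\kappa=n\|\E\Pi_g\|\le n,\qquad \gamma=1-\Big\|\int\rho\,d\mu-\int\rho\,d\mathrm{Haar}_G\Big\| .
\]
Given an angle $\theta$ and a unitary matrix $U$, define
\[
Z_U(w)=\det\big(1-e^{i(w/n-\theta)}U\big).
\]
Its zeros are the real numbers $\lambda$ such that $e^{i(\theta-\lambda/n)}$ is an eigenvalue of $U$.

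\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that the following holds. For each $n$ let $\mu$ satisfy \eqref{H} and $\gamma>0$, let $U_0\in G$ and $\theta\in\mathbb R$, and let
\[
m\ge n^{1+\varepsilon}\Big(1+\kappa+\frac1{n\gamma}\Big)^{C_\varepsilon},\qquad U=U_0\,g_m\cdots g_1 .
\]
If $G$ is orthogonal or symplectic, assume that $n|\sin\theta|\to\infty$. Then, as $n\to\infty$:
\begin{enumerate}
\item $Z_U/Z_U(i)$ converges in law, locally uniformly on $\CC$, to the same limit as for a Haar distributed element of $U(n)$.
\item The zeros of $Z_U$ converge in law, with vague convergence of all correlation measures, to the determinantal process with kernel
\[
\frac{\sin((x-y)/2)}{\pi(x-y)} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Up to normalization, the limit in the first statement is the stochastic zeta function of \cite{CNN}. The condition on $\theta$ excludes the points $\pm1$, where the Haar measures of $O(n)$ and $\USp(n)$ have other limits. We do not treat these points.
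\end{remark}

\subsection{Applications}

\subsubsection*{Reflections in sign vectors}
Take $G=O(n)$ and $g=1-2\Pi$, where $\Pi$ projects on a uniform element of $\{\pm1\}^n$. Then $\E\Pi=1/n$ and $\kappa=1$. Expanding the moments of the signs gives, in operator norm, $\E\Pi^{\otimes2}=P/n+O(n^{-2})$, where $P$ projects on $\sum e_j\otimes e_j$, and $\E\Pi^{\otimes j}=O(n^{-2})$ for $j=3,4$. Hence
\[
\E g^{\otimes4}=1-\frac8n+\frac4n\sum_{1\le i<j\le4}P_{ij}+O(n^{-2}).
\]
The operator $P_{12}+P_{34}$ has spectrum $\{0,1,2\}$, with $2$ simple. The same holds for the other two pairings, and $\|P_{12}P_{13}\|=1/n$. So the sum has only three eigenvalues above $1+o(1)$, and the three invariant tensors account for them. Thus $\gamma\ge(4+o(1))/n$, and Theorem \ref{main} applies for $m\ge n^{1+\varepsilon}$.

\subsubsection*{Rotations by a fixed angle}
Let $g\in O(n)$ rotate a uniform coordinate plane by $\pm\alpha$, with a fair sign, where $e^{ij\alpha}\ne1$ for $1\le j\le4$. Then $\kappa=2$. Let $E$ be the mean of $\rho$ when the angle is uniform instead. The weights of $SO(2)$ in $\rho$ lie in $[-4,4]$, so
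\[
c_\alpha(1-E)\le1-\textstyle\int\rho\,d\mu\le2(1-E)\le16/n .
\]
Kac's walk on $SO(n)$ has spectral gap $(n+2)/(2n(n-1))$ \cite{Maslen}. Hence $\gamma\ge c/n$, and again $n^{1+\varepsilon}$ steps suffice.

\subsubsection*{The symmetric group}
If $\mu$ is carried by $\mathcal S_n$, or by one of the wreath products of \cite{BNR}, then $\sum_{i,j}|(W_s)_{ij}|^4=n$ for all $s$, so $\gamma=0$. The local limits for these groups are superpositions of lattices \cite{NN}. The hypothesis on fourth moments therefore cannot be dropped.

\subsection{Reductions}

The theorem concerns arbitrary sequences of data. It is thus equivalent to a statement uniform in the data, and we may condition on them.

Write $g=1+V(u-1)V^*$, where $V$ is an $n\times r$ isometry and $u$ is a diagonal unitary matrix. If the rank is less than $r$, complete $V$ by a uniformly random frame in the orthogonal complement. From now on a step means the pair $(V,u)$. Put $K=\log n+2\kappa+4r+2/(n\gamma)$. After halving $\varepsilon$ and absorbing the extra steps in $U_0$, we may assume that
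\[
m=\lceil n^{1+\varepsilon}K^{C_\varepsilon}\rceil .
\]
An event is \emph{overwhelming} if it fails with probability $O(m^{-A})$ for every $A$. Since $\log m=O(K)$, a failure probability $e^{-cK^2}$ is small enough.

Draw $\lceil e^{K^2}\rceil$ independent steps and replace $\mu$ by their empirical measure. With overwhelming probability $m$ draws from this list contain no repeated index, and given this event the law of the walk is unchanged. By Chebyshev's inequality we may therefore assume that
\begin{equation}\label{red}
\#\operatorname{supp}\mu\le\lceil e^{K^2}\rceil,\qquad \|\E VV^*\|\le K/n,\qquad \gamma\ge1/(nK),
\end{equation}
and that \eqref{H} holds with $\sigma$ halved. Below, $n$ is large. The constants $c,C$ and those implied by $\lesssim$ may depend on $r,\sigma,\varepsilon$, but the exponents in $K^{O(1)}$ are absolute.

\section{Every vector becomes Gaussian}\label{sec:gauss}

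A subspace of $\CC^n$ is \emph{isotropic} if the bilinear form defining $G$ vanishes on it. For $U(n)$ this is no condition. The letter $X$ denotes an $n\times r$ matrix with $|X|\le R$, where $R$ is fixed. We put $B=m/n$. All results of this section hold equally for walks of any length between $m/2$ and $m$.

\subsection{A fixed vector}

\begin{lemma}\label{clt}
There is an integer $t\in[nK^3,nK^{O(1)}]$ such that, for every $n\times r$ isometry $Y$ and every $X$ with isotropic range,
\[
\E\exp\big(i\sqrt n\Re\tr(Y^*W_tX)\big)=e^{-|X|^2/4}+O(n^{-c}).
\]
\end{lemma}

\begin{proof}
It suffices to take $|X|=1$ and to show that $\sqrt n\Re\tr(Y^*W_tX)$, whose second moment is bounded, is within $O(n^{-c})$ of $\mathcal N(0,1/2)$ in Kolmogorov distance.

Call \emph{mixer} a product of $\lceil nK^3\rceil$ consecutive steps. Its moments of degrees two and four agree with the Haar moments up to $n^{O(1)}e^{-K^2}$. We choose $t$ so that $W_t=h'Wh$, where $h,h'$ are mixers and $W$ is as follows.
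\begin{itemize}
\item If $K\le n^{1/100}$, $W$ consists of $q=\lceil nK^3\rceil$ steps, all called active.
\item Otherwise $W$ consists of $q=\lceil n\log^2n\rceil$ active steps alternating with $q+1$ mixers.
\end{itemize}
Reveal the inactive steps first and then the active ones in order. Let $\overline W$ be $W$ with its active steps replaced by $\bar g$. The martingale associated with $\sqrt n\tr(Y^*W_tX)$ starts from $T_0=\sqrt n\tr(Y^*h'\overline WhX)$ and has increments
\[
\xi_s=\sqrt n\tr\big(Y_s^*(g^{(s)}-\bar g)X_s\big),\qquad X_s=A_shX,\quad Y_s=B_sh'^*Y .
\]
Here $g^{(s)}$ is the $s$-th active step, $A_s\in G$ is the part of $W$ before it, and the contraction $B_s^*$ is the part of $\overline W$ after it. Put $\Sigma=\E VV^*$ and $\Xi=\|\sum A_s^*\Sigma A_s\|+\|\sum B_s^*\Sigma B_s\|$. Then
\[
q\le n^{1.05},\qquad \E|\overline W|^2\lesssim1,\qquad \E\,\Xi\lesssim n^{0.05}.
\]
Indeed, in the first case $\Xi\le2qK/n$, and $\|\bar g^{\,q}\|^2\le2/n$ by Jensen's inequality. In the second case $|\bar g|^2\le n-\sigma$, so a mixer followed by $\bar g$ multiplies mean squared norms by at most $1-c/n$. The summands in $\Xi$ have conditional means at most $2r/n$, forwards in time for $A_s$ and backwards for $B_s$, and (A1) applies.

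The remaining expectations have degree two or four in each of $h,h'$, so we may take $h,h'$ Haar distributed (on $SO(n)$ if $G=O(n)$). Since $|g-\bar g|\le4\sqrt r$, two applications of (A5) give $\E|\xi_s|^4\lesssim n^{-2}$.

Let $\mathcal V$ be the sum of the conditional variances of the $\Re\xi_s$. Then $\sqrt{\mathcal V}$ is a seminorm in $hX$. Its Lipschitz constant $L$ satisfies
\[
L^2\le4n\sup_{|X'|=1}\sum_s\E_V|V^*Y_s|^2|V^*A_sX'|^2\le4n\Big(\Xi\sum_s\E_V|V^*Y_s|^4\Big)^{1/2},
\]
so $\E_{h'}L^4\lesssim q\Xi$. The same holds with the roles of $h$ and $h'$ exchanged. As $\E_{h,h'}\mathcal V^2\lesssim(q/n)^2$, the Poincar\'e inequality gives
\[
\operatorname{Var}_{h,h'}\mathcal V\lesssim n^{-1}(q/n)(q\Xi)^{1/2},
\]
which has mean $O(n^{-0.4})$. By invariance $\E_{h,h'}\mathcal V$ does not depend on the active steps. By isotropy it therefore equals $\frac12-\E_{h,h'}(\Re T_0)^2$, and $\E_{h,h'}|T_0|^2=|\overline W|^2/n\le1$. Hence $\E|\mathcal V-\frac12|^2\lesssim n^{-0.4}$ and $\E|T_0|^2\lesssim1/n$. We conclude by (A4).
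\end{proof}

\subsection{Concentration along a trajectory}

To pass from one vector to all vectors we need failure probabilities of order $e^{-n}$. These are not available in general, because a localized vector may simply be missed by the steps. So we work on an event that limits localization.

With a pair $(s,g)$, where $0\le s<m$ and $g=(V,u)$, associate the isometry $\tV=W_s^*V$. Give these pairs the measure
\[
\nu=\sum_{s=0}^{m-1}\delta_s\otimes(\delta_{g_{s+1}}+\mu).
\]
Cut time into blocks of $n$ steps, the last possibly shorter. By (A1) the event
\[
\mathcal G:\qquad\Big\|\sum_{s\in I}V_{s+1}V_{s+1}^*\Big\|\le K^2\ \text{ and }\ \Big\|\int_I\tV\tV^*\,d\nu\Big\|\le K^2\quad\text{for every block }I
\]
is overwhelming. Define
\[
H_k(x)=\int|\tV^*x|^2\,\mathbf 1_{|\tV^*x|^2>1/k}\,d\nu,\qquad
\mathcal P(k,\delta)=\mathcal G\cap\Big\{\sup_{|x|\le1}H_k(x)\le\delta B\Big\}.
\]
Write $Pf(X)=\E f(gX)$, and let $t$ be as in Lemma \ref{clt}.

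\begin{lemma}\label{conc}
Let $f$ be a real function such that $|\nabla f(0)|$ and the Lipschitz constant of $\nabla f$ are $O(K)$. Let $I=[s_0,s_1)$ be a union of blocks, and let $X$ depend only on $g_1,\dots,g_{s_0}$. For $y>0$, outside an event of probability $2e^{-y}$, the event $\mathcal P(k,\delta)$ implies
\[
\frac1n\Big|\sum_{s\in I}(f-P^tf)(W_sX)\Big|\le K^{O(1)}\Big(1+\sqrt\delta\,B+\sqrt{By/k}\Big).
\]
\end{lemma}

\begin{proof}
Put $X_s=W_sX$ and $J=n^{-1}\sum_{j<t}P^jf$. On the ball of radius $R$, $\nabla J$ is bounded by $K^{O(1)}$ and is $K^{O(1)}$-Lipschitz. Since $J-PJ=(f-P^tf)/n$, the quantity to be estimated is
\[
J(X_{s_0})-J(X_{s_1})+\sum_{s\in I}\Big(D_s(g_{s+1})-\int D_s\,d\mu\Big),\qquad D_s(g)=J(gX_s)-J(X_s).
\]
By Taylor's formula $|D_s(g)|\le ab$, where $a=|V^*X_s|$ and $b=2|V^*\nabla J(X_s)|+K^{O(1)}a$. We claim that on $\mathcal G$
\begin{equation}\label{bsq}
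\int_Ib^2\,d\nu\le K^{O(1)}B .
\end{equation}
By \eqref{red} and the definition of $\mathcal G$, we only need to bound $\sum|V_{s+1}^*Y_s|^2$ over one block, where $Y_s=\nabla J(X_s)$. For a subinterval $[p,q)$ of the block,
\[
|X_q-X_p|^2=\Big|\sum_{p\le s<q}V_{s+1}(u_{s+1}-1)V_{s+1}^*X_s\Big|^2\le4K^2\sum_{p\le s<q}|V_{s+1}^*X_s|^2 .
\]
Hence $\sum|Y_q-Y_p|^2\le K^{O(1)}$ for every family of disjoint subintervals. As in the Rademacher--Menshov argument, write $Y_s$ as its initial value plus at most one increment from each of the $O(\log n)$ dyadic generations. Each fixed increment $Y'$ satisfies $\sum_s|V_{s+1}^*Y'|^2\le K^2|Y'|^2$. Summing over each generation and using the Cauchy--Schwarz inequality proves \eqref{bsq}.

Now split $D_s$ according to whether $a^2>rR^2/k$. Applying $\mathcal P(k,\delta)$ to the columns of $X/R$ gives $\int_I a^2\mathbf 1_{a^2>rR^2/k}\,d\nu\lesssim\delta B$. By \eqref{bsq}, this part and its compensator contribute at most $K^{O(1)}\sqrt\delta B$. The other part is a sum of martingale differences $\xi_s$ with $\sum(\xi_s^2+\E[\xi_s^2\mid g_1,\dots,g_s])\le K^{O(1)}B/k$ on $\mathcal G$. Apply (A2).
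\end{proof}

\subsection{No vector stays localized}

\begin{lemma}\label{scale}
Let $B^{-1/8}\le\delta\le1$ and $1\le k\le k'\le\min(kB^{1/2},nB^{-1/8})$. With overwhelming probability, $\mathcal P(k,\delta)$ implies $\mathcal P(k',K^{O(1)}\delta^{1/4})$.
\end{lemma}

\begin{proof}
Put $\delta_1=\delta^{1/4}$. We first attach a short code to each $x$ with $|x|\le1$, working on $\mathcal G$.

Start from $\hat x=0$ and read the blocks in order, writing $e=x-\hat x$. Let $h$ be the contribution of the current block $I$ to $H_{4k'}(e)$. If $h\le\delta_1$, do nothing. Otherwise call $I$ \emph{exceptional} and consider
\[
z=K^{-2}\int_I\tV\tV^*e\;\mathbf 1_{|\tV^*e|^2>1/(4k')}\,d\nu .
\]
We have $\langle z,e\rangle=h/K^2$ and $|z|^2\le h/K^2$, so $|e-z|^2\le|e|^2-\delta_1/K^2$. Inductively $|e|\le1$, so $h\le K^2$. It follows that $z/(4\sqrt{rk'})$ is a convex combination of columns of the matrices $\tV$ of this block, multiplied by $0,\pm1$ or $\pm i$. The mean of $q$ independent draws from this combination has mean square error at most $1/q$. So there is a vector $\hat z$, equal to $4\sqrt{rk'}$ times an average of $q=\lceil Ck'K^4\delta_1^{-2}\rceil$ such terms, with $|z-\hat z|\le\delta_1/(8K^2)$. At the end of the block we add $\hat z$ to $\hat x$.

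Each update lowers $|e|^2$ by at least $\delta_1/(2K^2)$, so at most $2K^2/\delta_1$ blocks are exceptional. The code of $x$ lists, for every term used, its time, its element of $\operatorname{supp}\mu$, its column and its coefficient. By \eqref{red} there are at most $\exp(K^{O(1)}k'\delta_1^{-3})$ possible codes.

Fix a code. It divides time into at most $3K^2/\delta_1$ intervals. On each of them $\hat x$ is constant and \emph{depends only on the steps before that interval}. The codes that occur give $|\hat x|\le2$; we replace $\hat x$ by $0$ when this fails. On one interval apply Lemma \ref{conc} to $\hat x$ and
\[
f(x)=n\,\E\Big(|V^*x|-\frac1{4\sqrt{k'}}\Big)_+^2 .
\]
Take $y=K^{O(1)}k'\delta_1^{-3}$, large enough for a union bound over all codes and intervals. Then $y/k\le K^{O(1)}\delta B$. Moreover, for $|x|\le2$,
\[
P^tf(x)\le16nk'\,\E|V^*W_tx|^4\lesssim k'/n\le\delta .
\]
The part of $H_{4k'}(\hat x)$ coming from this interval and from the $\mu$-component of $\nu$ is at most $\frac4n\sum_s f(W_s\hat x)$, hence at most $K^{O(1)}\sqrt\delta B$.

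The same bound holds for the component carried by the actual steps. Indeed, the terms larger than $4/k$ contribute at most $4\delta B$ on $\mathcal P(k,\delta)$. By Chernoff's bound, outside probability $e^{-y}$ the other terms sum to at most twice their compensator plus $4y/k$.

Finally, since $x=e+\hat x$, we have $H_{k'}(x)\le4H_{4k'}(e)+4H_{4k'}(\hat x)$ block by block. We use this on the blocks that are not exceptional, and the bound $K^2$ on the others. This gives
\[
H_{k'}(x)\le\frac{2K^4}{\delta_1}+8\delta_1B+\frac{K^{O(1)}}{\delta_1}\sqrt\delta B\le K^{O(1)}\delta^{1/4}B.\qedhere
\]
\end{proof}

A \emph{port} of the walk is a pair $(\tV,u)=(W_s^*V,u)$, where $s$ is uniform in $\{0,\dots,m-1\}$ and $(V,u)$ is an independent step. Inserting this step at time $s$ multiplies $U$ on the right by $1+\tV(u-1)\tV^*$. We write $\Ep$ for the expectation over ports, the walk being frozen.

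\begin{proposition}\label{gauss}
Fix $R$, a bounded measurable function $\chi$ and a unit vector $e\in\CC^r$. If $C_\varepsilon$ is large enough, then with overwhelming probability
\begin{align}
\Big|\Ep\,\chi(u)e^{i\sqrt n\Re\tr(\tV^*X)}-e^{-|X|^2/4}\,\E\chi(u)\Big|&\le n^{-c},\label{G1}\\
\big\|n\,\Ep\,\chi(u)\tV ee^*\tV^*-\E\chi(u)\big\|&\le n^{-c},\label{G2}
\end{align}
where \eqref{G1} holds simultaneously for all $X$ with isotropic range and $|X|\le R$.
\end{proposition}

\begin{proof}
We have $\mathcal P(1,B^{-1/8})=\mathcal G$. Since $B\gtrsim n^\varepsilon K^{C_\varepsilon}$, at most $2/\varepsilon+2$ applications of Lemma \ref{scale} lead to $k=\max(1,nB^{-1/8})$. For large $C_\varepsilon$, each one replaces $\delta$ by at most $\delta^{1/5}$. So $\mathcal P(k,B^{-c_1})$ is overwhelming, with $c_1>0$ depending only on $\varepsilon$.

Apply Lemma \ref{conc} with $y=nK^2$ at the points of a $1/B$-net of the ball of radius $R$. This net has $e^{O(nK)}$ points. With overwhelming probability,
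\[
\sup_{|X|\le R}\frac1m\Big|\sum_{s<m}(f-P^tf)(W_sX)\Big|\le K^{O(1)}\big(B^{-c_1/2}+B^{-7/16}\big)\le n^{-c}.
\]
Take for $f$ the real and imaginary parts of $\E\chi(u)e^{i\sqrt n\Re\tr(V^*X)}$ and of $n\E\chi(u)|e^*V^*x|^2$. They satisfy the hypothesis by \eqref{red}. The value of $P^tf$ is given by Lemma \ref{clt} in the first case and by the second Haar moments in the other.
\end{proof}

\section{The local law}\label{sec:local}

For $\Im w>0$ and $z=e^{i(w/n-\theta)}$, put
\[
F(w)=zU(1-zU)^{-1},\qquad\psi(w)=\frac1n\tr F(w)=i\frac{Z_U'(w)}{Z_U(w)},\qquad\Psi(w)=\tV^*F(w)\tV .
\]
Summing over all zeros of $Z_U$, we have
\begin{equation}\label{poisson}
\Re\psi(w)+\frac12=\sum_\lambda\frac{\Im w}{|w-\lambda|^2}.
\end{equation}

\subsection{The resolvent seen from a port}

Call a walk \emph{good} if \eqref{G1} holds for $\chi=1$ and $R=4$, and \eqref{G2} holds for $\chi\in\{1,1-u_{11},\dots,1-u_{rr}\}$ and for $e$ among the vectors $e_j$, $(e_j+e_l)/\sqrt2$, $(e_j+ie_l)/\sqrt2$, $j\ne l$. Put $\Theta(x)=\min(x^2,|x|)$. Label the eigenvalues by the zeros $\lambda$ in a period centred at $\Re w$, and let $F^L(w)$ be the part of $F(w)$ corresponding to $|w-\lambda|\ge L$.

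\begin{lemma}\label{far}
Let the walk be good and $L\ge1$. Suppose that for all $y\ge L$ there are $O(y)$ zeros within distance $y$ of $\Re w$. Then
\[
\Ep\,\Theta\big(\|\tV^*F^L(w)\tV-\tfrac1n\tr F^L(w)\|\big)\lesssim L^{-1}+n^{-c}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ project on an isotropic subspace of dimension $d\ge1$, and put $Q=(n/d)|\Pi\tV e|^2$. Let $x$ be complex Gaussian with covariance $\Pi/d$, so that $\Prob(|x|>2)\lesssim1/d$. Averaging \eqref{G1} with $X=2xe^*$ gives $\Ep e^{-Q}=e^{-1}+O(1/d+n^{-c})$. By \eqref{G2}, $\Ep Q=1+O(n^{-c})$. Since $e^{1-Q}-1+(Q-1)\gtrsim\Theta(Q-1)$, we get $\Ep\Theta(Q-1)\lesssim1/d+n^{-c}$. By polarization,
\begin{equation}\label{split}
n\tV^*\Pi\tV-d=A+A',\qquad\|A\|_{L^2}\lesssim\sqrt d+n^{-c}d,\qquad\|A'\|_{L^1}\lesssim1+n^{-c}d .
\end{equation}
This extends to every spectral projection of $U$. Indeed, eigenvectors with eigenvalues in the open upper half circle span an isotropic subspace, and likewise for the lower half circle. Each of the eigenspaces for $\pm1$ is an orthogonal sum of two isotropic subspaces and at most one line, and for a line \eqref{G2} suffices.

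The eigenvalues of $F(w)/n$ are $k(w-\lambda)$, where $k(\zeta)=e^{i\zeta/n}/(n(1-e^{i\zeta/n}))$. On the chosen period $|k(\zeta)|\lesssim|\zeta|^{-1}$ and $|k'(\zeta)|\lesssim|\zeta|^{-2}$. Sum by parts on each side of $\Re w$, using \eqref{split} with $d\lesssim|w-\lambda|$. The matrix in the statement is then the sum of a term of size $O(L^{-1/2}+n^{-c}\log n)$ in $L^2$ and a term of size $O(L^{-1}+n^{-c}\log n)$ in $L^1$.
\end{proof}

\subsection{Inserting the steps one at a time}

For a small constant $c_0>0$, put $\epsilon=n^{-c_0}$. We say that $U$ is \emph{$L$-regular} if
\[
|\psi(w)|\le2(\Im w)^{-0.95}+\epsilon\qquad\text{whenever }\ \Im w\ge(|\Re w|+L)^{0.05}.
\]

\begin{proposition}\label{local}
For every $A$, the matrix $U$ is $L$-regular outside probability $Ce^{-L^c}+O(m^{-A})$. The same holds for all lengths between $3m/4$ and $m$.
\end{proposition}

\begin{proof}
Let $j_0=\lceil n\log^2n\rceil$. Build the walk from one of length $m-j_0$ by inserting steps at ports. The index $j$ refers to the stage at which $j$ insertions remain. With overwhelming probability all these walks are good.

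One insertion gives
\[
\psi_{j-1}=\psi_j+i\Delta_j',\qquad\Delta_j=\log\det(1+(1-u)\Psi_j).
\]
Since $\Re\Psi_j>-1/2$, we can write $\Psi_j=S(1-S)^{-1}$ with $\|S\|<1$, and then $\Delta_j=\tr\log(1-uS)-\tr\log(1-S)$. Thus $|\Im\Delta_j|\le r\pi$. Expanding for small $\Psi_j$, we obtain
\begin{equation}\label{Delta}
|\Im\Delta_j|^2+\big|\Im\big(\Delta_j-\tr(1-u)\Psi_j\big)\big|\lesssim\Theta(\|\Psi_j\|).
\end{equation}

Let $a=\E\tr(1-u)$, so that $|a|\le2r$ and $\Re a=\frac12\E|g-1|^2\ge\sigma/2$. Fix $w$ with $\eta=\Im w$ larger than a suitable constant. Put
\[
w_j=w+iaj,\qquad\eta_j=\Im w_j,\qquad\mathcal D_j=\{|\zeta-w_j|\le\eta_j/4\},\qquad b_j=\eta_j^{-0.95}+\epsilon .
\]
Let $\mathcal E_j$ be the event that, for all $l\in[j,j_0]$, the walk at stage $l$ is good and $|\psi_l|\le b_l$ on $\mathcal D_l$. On $\mathcal D_{j_0}$ we trivially have $|\psi_{j_0}|\le1/n$.

\emph{One step.} Assume $\mathcal E_j$. Since $\Re\psi_j>-1/2$, the function $\psi_j$ is bounded by a constant on the disc of radius $\eta_j/2$ around $w_j$. By the three circles theorem, $|\psi_j|\lesssim b_j^{3/4}$ on the disc $\mathcal D_j^+$ of radius $2^{1/4}\eta_j/4$.

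Lemma \ref{far} applies at every $\zeta\in\mathcal D_j^+$ with $L=\Im\zeta$, in which case $F^L=F$. To check its hypothesis for $\Im\zeta\le y\le n$, choose $l\ge j$ with $\eta_l\asymp y$. By \eqref{poisson} at $w_l$, the count at stage $l$ is $O(y)$. The $l-j=O(y)$ later insertions change it by $O(y)$, by interlacing. For $y>n$ the hypothesis is trivial. The same count gives $\frac1n\tr|F_j(\zeta)|\lesssim\log n$.

Choose $c_0$ so small that $\epsilon^{3/2}$ dominates the errors $n^{-c}\log n$. Then \eqref{G2}, Lemma \ref{far} and \eqref{Delta} give
\[
\Ep|\Im\Delta_j|^2+|\Im(\Ep\Delta_j-a\psi_j)|\lesssim\eta_j^{-1}+\epsilon^{3/2}\qquad\text{on }\mathcal D_j^+.
\]
Now use the gradient estimate for harmonic functions, together with $\psi_j(\zeta)+ia\psi_j'(\zeta)=\psi_j(\zeta+ia)+O(\eta_j^{-2})$. For $\zeta\in\mathcal D_{j-1}$ we get
\begin{equation}\label{step}
\psi_{j-1}(\zeta)=\psi_j(\zeta+ia)+\xi_j(\zeta)+O\big(\eta_j^{-2}+\epsilon^{3/2}\eta_j^{-1}\big).
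\end{equation}
Here $\xi_j=i(\Delta_j'-\Ep\Delta_j')\mathbf 1_{\mathcal E_j}$ is a martingale difference, and
\[
|\xi_j|\lesssim\eta_j^{-1},\qquad|\xi_j'|\lesssim\eta_j^{-2},\qquad\Ep|\xi_j|^2\lesssim b_j\eta_j^{-2}.
\]

\emph{Iteration.} Since $\mathcal D_{l-1}+ia\subset\mathcal D_l$, on $\mathcal E_{j+1}$ we may iterate \eqref{step} from any $\zeta\in\mathcal D_j$ up to stage $j_0$. The error terms sum to $O(\eta_j^{-1}+\epsilon^{3/2}\log n)\le b_j/4$. The martingale has increments $O(1/\eta_j)$ and total conditional variance $O(b_j/\eta_j)$. By (A3) it exceeds $b_j/4$ with probability at most $4e^{-cb_j\eta_j}$. It is $O(1/\eta_j)$-Lipschitz in $\zeta$, so it is enough to control it on a net of mesh $1$.

Consequently, if all the walks are good, $\mathcal E_0$ holds outside probability
\[
C\sum_j\eta_j^2\exp(-c\eta_j^{0.05})\lesssim\exp(-c'\eta^{0.05}).
\]
A union bound over the points $w\in\mathbb Z+i\mathbb Z$ of the region ends the proof.
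\end{proof}

We shall also use regularity in integrated form. If $U$ is $L$-regular and $\Lambda(z)=C(|z|+L)^{0.1}+C\epsilon(|z|+L)$, then
\begin{equation}\label{growth}
\Big|\frac{Z_U(z)}{Z_U(iL)}\Big|\le e^{(\Im z)_-+\Lambda(z)}\quad(z\in\CC),\qquad\Big|\frac{Z_U(iL)}{Z_U(w)}\Big|\le e^{\Lambda(w)}\quad(\Im w\ge\eta_*),
\end{equation}
for any fixed $\eta_*>0$. For a point of the regular region, integrate $\psi$ up to height $|z|+L$, then across, then down to $iL$. Between the real axis and the height $\eta_0=(|\Re z|+L)^{0.05}$, formula \eqref{poisson} gives $-1/2\le\partial_\eta\log|Z_U|=\Re\psi\lesssim\eta_0/\eta$. In the lower half-plane use
\begin{equation}\label{sym}
Z_U(z)=c_U\,e^{iz}\,\overline{Z_U(\bar z)},\qquad|c_U|=1 .
\end{equation}

\section{The sine kernel}\label{sec:sine}

\subsection{Fisher--Hartwig reflections}

For $|u|=1$, $u\ne1$, put $\omega=(n+1)/(1-u)$, so that $\Re\omega=(n+1)/2$. Let $R_u=1+(e^{i\varphi}-1)vv^*$, where $v$ is uniform on the unit sphere of $\CC^n$ and $\varphi\in(0,2\pi)$ is independent of $v$, with density proportional to
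\[
\sin^{n-1}(\varphi/2)\,e^{-\varphi\Im\omega}.
\]
This is the weight of \cite{BNR} with parameter $(n-1)/2-i\Im\omega$. We set $R_1=1$. For integers $\ell_1>\dots>\ell_n$, let $\chi_\ell=\det(t_i^{\ell_j})/\det(t_i^{-j})$ be the corresponding irreducible character of $U(n)$, written in terms of the eigenvalues $t_i$.

\begin{lemma}\label{char}
After cancellation of common factors,
\[
\E\chi_\ell(UR_u)=\chi_\ell(U)\prod_{j=1}^n\frac{\omega-j}{\omega+\ell_j}.
\]
Moreover $e^{i\varphi}-u\to0$ in probability as $n\to\infty$, uniformly in $u$.
\end{lemma}

\begin{proof}
By Schur's lemma the multiplier is $\E\chi_\ell(R_u)/\chi_\ell(1)$. With $x=e^{i\varphi}$, Weyl's formula gives (see \cite{GP})
\[
\frac{\chi_\ell(x,1,\dots,1)}{\chi_\ell(1)}=\frac{(n-1)!}{(x-1)^{n-1}}\sum_j\frac{x^{\ell_j+n}}{\prod_{i\ne j}(\ell_j-\ell_i)}.
\]
The density of $\varphi$ is proportional to $(x-1)^{n-1}e^{i\varphi(\omega-n)}$. So, up to a factor independent of $\ell$, the multiplier is
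\[
\sum_j\frac1{(\omega+\ell_j)\prod_{i\ne j}(\ell_j-\ell_i)}=\frac{(-1)^{n-1}}{\prod_j(\omega+\ell_j)}.
\]
The trivial character fixes this factor, and integer $\omega$ follows by continuity. For the character $\tr$ we find $\E x=1-n/\omega=u+O(1/n)$, which gives the last assertion.
\end{proof}

\subsection{Asymptotic behavior}

\begin{proposition}\label{relax}
Fix $c_1>0$. Let $U$ be $N$-regular and let $u_1,\dots,u_N$ satisfy $\sum\Re(1-u_i)\ge c_1N$. Put $U''=UR_{u_1}\cdots R_{u_N}$, with independent factors. As $n\to\infty$ and then $N\to\infty$,
\begin{equation}\label{ratios}
\E\prod_{a=1}^l\frac{Z_{U''}(z_a)}{Z_{U''}(w_a)}\longrightarrow\det\Big(\frac{e(z_a,w_b)}{w_b-z_a}\Big)\Big/\det\Big(\frac1{w_b-z_a}\Big),
\end{equation}
where $e(z,w)=1$ if $\Im w>0$ and $e(z,w)=e^{i(z-w)}$ if $\Im w<0$. The convergence is uniform in $U$ and the $u_i$, and locally uniform in the distinct points $z_a\in\CC$, $w_b\in\CC\setminus\mathbb R$. The Haar measure of $U(n)$ gives the same limit.
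\end{proposition}

\begin{proof}
We may take $\theta=0$. Put $x=e^{iz/n}$ and $y=e^{iw/n}$.

\medskip\noindent\emph{A) Reduction to one ratio.}
Reduce $t^p$ modulo the characteristic polynomial of $U$, writing $t^p\equiv\sum_{j=1}^nc_{p,j}(U)t^{-j}$. Reducing $1/(1-yt)$ in the same way, with $t=1/x$, gives for $\Im w>0$
\begin{equation}\label{Q}
Q_U(z,w):=\frac{Z_U(z)/Z_U(w)-1}{n(y/x-1)}=\frac1n\sum_{p\ge0}\sum_{j=1}^nc_{p,j}(U)\,y^px^j .
\end{equation}
For $\Im w<0$ the expansion is instead $nQ_U=-\sum_j(x/y)^j-\sum_{p<-n}\sum_jc_{p,j}y^px^j$.

Take distinct $p_b\notin[-n,-1]$ and distinct $j_a$. By Cramer's rule, $\det(c_{p_b,j_a})$ is, up to sign, the character whose exponents are obtained from $-1,\dots,-n$ by replacing the $-j_a$ with the $p_b$. By Lemma \ref{char}, one reflection multiplies its mean by $\prod_a(\omega-j_a)/\prod_b(\omega+p_b)$. Hence
\[
\E\det\big(c_{p_b,j_a}(U'')\big)=\det\big(\E c_{p_b,j_a}(U'')\big).
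\]
Expanding in minors, we see that expectation also commutes with the determinant
\[
\det\Big(\frac{Z_{U''}(z_a)/Z_{U''}(w_b)}{n(y_b/x_a-1)}\Big)=\det\Big(\frac1{n(y_b/x_a-1)}\Big)\prod_a\frac{Z_{U''}(z_a)}{Z_{U''}(w_a)}.
\]
In view of \eqref{sym}, it remains to prove that $\E Q_{U''}(z,w)\to0$ for $\Im w>0$. Under the Haar measure all these minors have mean zero, which gives the last assertion.

\medskip\noindent\emph{B) An exact formula.}
Put $b_i=1-u_i$, $\beta=\sum b_i$, $A(k)=\prod(1-b_ik)$ and $\mathsf D=-i\partial_z$. Let $S=\frac n{n+1}\sum b_iE_i$, where the $E_i$ are independent standard exponential variables. Since $(1+p/\omega)^{-1}=\E e^{-pE_1/\omega}$, Lemma \ref{char} and \eqref{Q} give
\begin{equation}\label{exact}
\E Q_{U''}(z,w)=\E\Big[A\big(\tfrac n{n+1}\mathsf D\big)Q_U(z,w+iS)\Big].
\end{equation}

Write $w'=w+iS$, so that $\Im w'\ge\Im w$, and $Q(z)=Q_U(z,w')=\sum_jq_je^{ijz/n}$. By \eqref{growth}, and the maximum principle near the zeros of the denominator,
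\[
|Q(z)|\le e^{(\Im z)_-+\Lambda(z)+\Lambda(w')}.
\]
Let $\Gamma$ be the contour at distance $N^{-0.9}$ from $[0,1]$. For $k\in\Gamma$,
\[
\widehat Q(k):=\sum_j\frac{q_j}{k-j/n}=i\int_0^\infty Q(z)e^{-ikz}\,dz,
\]
where we integrate along a ray on which $|e^{i(k'-k)z}|\le e^{-N^{-0.9}|z|}$ for all $k'\in[0,1]$. For $n$ large in terms of $N$, this gives $|\widehat Q(k)|\le\exp(CN^{0.1}+\Lambda(w'))$. Hence, for entire $f$ and bounded $z$,
\begin{equation}\label{mult}
|f(\mathsf D)Q(z)|=\Big|\frac1{2\pi}\oint_\Gamma f(k)e^{ikz}\widehat Q(k)\,dk\Big|\le e^{CN^{0.1}+\Lambda(w')}\sup_\Gamma|f| .
\end{equation}
For $k'\in[0,1]$ we have $|1-b_ik'|^2=1-2k'(1-k')\Re b_i$. So, if $k'$ is the point of $[0,1]$ nearest to $k\in\Gamma$,
\begin{equation}\label{Abound}
|A(k)|\le\exp\big(CN^{0.1}-c_1Nk'(1-k')\big).
\end{equation}
We also have $\E e^{2\Lambda(w')}\le e^{CN^{0.1}}$ and $\Prob(|S-\beta|>N^{0.7})\le e^{-cN^{0.4}}$. By \eqref{mult} and \eqref{Abound}, we may therefore drop the factor $n/(n+1)$ in \eqref{exact} and assume that $|S-\beta|\le N^{0.7}$.

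\medskip\noindent\emph{C) The two ends of the segment.}
Let $\tau$ be the Taylor polynomial of degree $q=\lfloor N^{0.2}\rfloor$ of $A(k)e^{\beta k}$ at $0$. This function is bounded for $|k|\le N^{-1/2}$, so the coefficients satisfy $|\tau_j|\lesssim N^{j/2}$. With $u_*=\prod u_i$ we have $A(k)=u_*\bar A(1-k)$, where the bar conjugates coefficients. We claim that on $\Gamma$
\[
A(k)=e^{-\beta k}\tau(k)+u_*e^{-\bar\beta(1-k)}\bar\tau(1-k)+O(e^{-N^{0.2}}).
\]
Within $N^{-0.7}$ of an endpoint, the corresponding term approximates $A$, by the bound on the Taylor remainder. Further from that endpoint this term is $O(e^{-cN^{0.3}})$. Away from both endpoints so is $A$, by \eqref{Abound}.

Put $\widetilde Q(\zeta)=e^{-i\zeta}Q(\zeta)$. By the claim and \eqref{mult},
\[
A(\mathsf D)Q(z)=\big[\tau(\mathsf D)Q\big](z+i\beta)+u_*e^{iz}\big[\bar\tau(-\mathsf D)\widetilde Q\big](z-i\bar\beta)+O(e^{-cN^{0.2}}).
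\]
The point $i\beta$ has height of order $N$. By regularity, $Z_U(\zeta)/Z_U(w')$ is bounded for $|\zeta-i\beta|\le2N^{0.8}$. Hence $|Q|\lesssim N^{-0.8}$ on the circle of radius $N^{0.8}$ around $z+i\beta$. By \eqref{sym}, $|\widetilde Q|\lesssim N^{-1}$ on the circle of the same radius around $z-i\bar\beta$. By Cauchy's estimates both terms are at most
\[
CN^{-0.8}\sum_{j\le q}j!\,N^{j/2}N^{-0.8j}\lesssim N^{-0.8}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix an integer $M$ and put $N=rM$. Let $U_-=U_0W_{m-M}$, and let $F$ and $\psi$ now refer to $U_-$. Insert steps at $M$ independent ports of this walk. The resulting matrix $U'$ has the law of $U$. It equals $U_-$ times $N$ reflections, whose directions $v_1,\dots,v_N$ are the columns of the ports and whose eigenvalues $u_1,\dots,u_N$ are the corresponding diagonal entries. We compare it with $U''=U_-R_{u_1}\cdots R_{u_N}$.

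\emph{Comparison.} In both models the characteristic polynomial has the form
\begin{equation}\label{both}
Z_{U_-}(w)\det(1+\boldsymbol\Psi(w)T),\qquad\boldsymbol\Psi(w)=\big(v_i^*F(w)v_j\big)_{i,j\le N},
\end{equation}
where for $U''$ the $v_i$ are independent and uniform. The matrix $T$ is a polynomial in the eigenvalues of the reflections and the products $v_i^*v_j$. By \eqref{G2} and Lemma \ref{char}, in both models $T-\operatorname{diag}(1-u_i)\to0$ in probability.

Fix finitely many points $w$ of the upper half-plane and a large $L$. Suppose that the walk is good and $U_-$ is $L$-regular. Split $\boldsymbol\Psi(w)-\psi(w)$ according to whether $|w-\lambda|\ge L$.

The far part tends to zero in probability as $n\to\infty$ and then $L\to\infty$. For two columns of the same port this is Lemma \ref{far}, whose hypothesis follows from \eqref{poisson}. For columns of different ports, independence and \eqref{G2} give $\Ep|v_i^*F^Lv_j|^2\lesssim|F^L|^2/n^2\lesssim1/L$. For uniform vectors both cases follow from the same bound on $|F^L|^2/n^2$.

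The near part involves $O(L)$ orthonormal eigenvectors $x_\alpha$ of $U_-$. They span an isotropic subspace, by the assumption on $\theta$. Apply \eqref{G1} to the matrices $X$ whose columns lie in this subspace, for countably many $\chi$ and $R$. Conditionally on the walk, the variables $\sqrt n\,v_i^*x_\alpha$ are then asymptotically independent standard complex Gaussians, independent of the $u_i$. The same is true for uniform vectors. Thus the two conditional laws of $((\boldsymbol\Psi(w))_w,T)$ are asymptotically equal.

Since $\Re\boldsymbol\Psi\ge-\frac12(v_i^*v_j)$, tightness of $\boldsymbol\Psi$ at one point gives tightness as an analytic function on the upper half-plane. By \eqref{growth}, $Z_{U_-}/Z_{U_-}(i)$ is tight as well. So the two functions \eqref{both}, divided by $Z_{U_-}(i)$, have the same subsequential limits in law. These limits are not identically zero, because $\boldsymbol\Psi(i\eta)$ is small in probability for large $\eta$, by the far estimate with $L=\eta$. By Hurwitz's theorem they have no zeros in the upper half-plane. Therefore, for each fixed $M$, the functions $\psi_U$ and $\psi_{U''}$ have the same subsequential limits in law.

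\emph{Identification of the limit.} By Proposition \ref{local} and the law of large numbers, $U_-$ and the $u_i$ satisfy the hypotheses of Proposition \ref{relax}, with $c_1=\sigma/(4r)$, with probability tending to one as $n\to\infty$ and then $M\to\infty$. Condition on them. Differentiate \eqref{ratios} at $z_a=w_a$, using Cauchy's formula on disjoint circles, and note that $\overline{\psi(w)}=-1-\psi(\bar w)$. All joint moments of the values of $\psi_{U''}$ and their conjugates then have the same limits as under the Haar measure of $U(n)$.

Under the Haar measure $\psi(w)$ is sub-Gaussian uniformly in $n$, by (A6), so these moments determine the limit law. The law of $\psi_U$ does not depend on $M$. Letting $M\to\infty$, we conclude that $\psi_U$ converges in law to the Haar limit on the upper half-plane.

By \eqref{growth} and Proposition \ref{local}, $Z_U/Z_U(i)$ is tight as an entire function. It is determined by $\psi_U$, which proves the first statement. Hurwitz's theorem gives the convergence of the zeros, and for the Haar measure their limit is the sine process. Finally, an $L$-regular matrix has $O(L)$ zeros in $[-L,L]$ by \eqref{poisson}, and a period never contains more than $n$. By Proposition \ref{local}, the number of zeros in a fixed interval thus has bounded moments of all orders, and the correlation measures converge. \qed

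\section{Appendix: Some inequalities}

Here $\E_{s-1}$ is the conditional expectation with respect to a filtration, and the $\xi_s$ are real martingale differences.

\medskip\noindent(A1) \emph{Matrix Chernoff bound} \cite{Tropp}. If the $n\times n$ matrices $0\le X_s\le1$ are adapted and $\sum\|\E_{s-1}X_s\|\le v$ almost surely, then $\Prob(\|\sum X_s\|\ge y)\le ne^{2v-y}$.

\medskip\noindent(A2) \emph{Self-normalized bound.} For $v,y>0$,
\[
\Prob\Big(\big|\sum\xi_s\big|\ge\sqrt{2vy},\ \ \sum(\xi_s^2+\E_{s-1}\xi_s^2)\le v\Big)\le2e^{-y}.
\]
Indeed $e^{x-x^2/2}\le1+x+x^2/2$, so $\exp\sum\big(\lambda\xi_s-\frac{\lambda^2}2(\xi_s^2+\E_{s-1}\xi_s^2)\big)$ is a supermartingale.

\medskip\noindent(A3) \emph{Freedman's inequality} \cite{Freedman}. If $|\xi_s|\le b$ and $\sum\E_{s-1}\xi_s^2\le v$, then $\Prob(|\sum\xi_s|\ge y)\le2\exp\big(-y^2/(2v+2by)\big)$.

\medskip\noindent(A4) \emph{Martingale central limit theorem} \cite{Haeusler}. The Kolmogorov distance from $\sum\xi_s$ to $\mathcal N(0,1)$ is at most $C\big(\sum\E\xi_s^4+\E|\sum\E_{s-1}\xi_s^2-1|^2\big)^{1/5}$.

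\medskip\noindent(A5) \emph{Concentration of the Haar measure} \cite[Ch.~5]{Meckes}. On $U(n)$, $SO(n)$ and $\USp(n)$, with the Hilbert--Schmidt metric, $\operatorname{Var}f\le Cn^{-1}\E|\nabla f|^2$. In particular $\E|\tr(Ah)|^4\le C|A|^4/n^2$ for Haar distributed $h$.

\medskip\noindent(A6) \emph{Szeg\H o's bound} \cite[Ch.~6]{Simon}. If $h$ is Haar distributed on $U(n)$ and $f$ is a smooth real function of mean zero on the circle, then $\E e^{\tr f(h)}\le\exp\sum_{k\ge1}k|\hat f_k|^2$.

\begin{thebibliography}{99}\small
\bibitem{AL} A. Adhikari, B. Landon, Local law and rigidity for unitary Brownian motion, Probab. Theory Related Fields 187 (2023).
\bibitem{BS} \'A. Backhausz, B. Szegedy, On the almost eigenvectors of random regular graphs, Ann. Probab. 47 (2019).
\bibitem{BOS} A. Borodin, G. Olshanski, E. Strahov, Giambelli compatible point processes, Adv. in Appl. Math. 37 (2006).
\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
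\bibitem{BHNY} P. Bourgade, C. Hughes, A. Nikeghbali, M. Yor, The characteristic polynomial of a random unitary matrix: a probabilistic approach, Duke Math. J. 145 (2008).
\bibitem{BNR} P. Bourgade, A. Nikeghbali, A. Rouault, Ewens measures on compact groups and hypergeometric kernels, S\'eminaire de Probabilit\'es XLIII, Springer, 2011.
\bibitem{CNN} R. Chhaibi, J. Najnudel, A. Nikeghbali, The circular unitary ensemble and the Riemann zeta function: the microscopic landscape and a new approach to ratios, Invent. Math. 207 (2017).
\bibitem{EY} L. Erd\H os, H.-T. Yau, A Dynamical Approach to Random Matrix Theory, AMS, 2017.
\bibitem{Freedman} D. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975).
\bibitem{FK} A. Frieze, R. Kannan, Quick approximation to matrices and applications, Combinatorica 19 (1999).
\bibitem{GP} V. Gorin, G. Panova, Asymptotics of symmetric polynomials with applications to statistical mechanics and representation theory, Ann. Probab. 43 (2015).
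\bibitem{Haeusler} E. Haeusler, On the rate of convergence in the central limit theorem for martingales with discrete and continuous time, Ann. Probab. 16 (1988).
\bibitem{HL} J. Huang, B. Landon, Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, Probab. Theory Related Fields 175 (2019).
\bibitem{Jiang} Y. Jiang, Resolvent characteristics and quadratic mixing of Kac's walk on $SO(n)$, arXiv:2609.08018.
\bibitem{Katz} N. Katz, Larsen's alternative, moments, and the monodromy of Lefschetz pencils, in Contributions to Automorphic Forms, Geometry, and Number Theory, Johns Hopkins Univ. Press, 2004.
\bibitem{Liu} T. Liu, Kac's walk on rotation matrices mixes in $\Theta(n^2)$ steps: a proof discovered with AI, arXiv:2608.29403.
\bibitem{Maslen} D. Maslen, The eigenvalues of Kac's master equation, Math. Z. 243 (2003).
\bibitem{Meckes} E. Meckes, The Random Matrix Theory of the Classical Compact Groups, Cambridge Univ. Press, 2019.
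\bibitem{NN} J. Najnudel, A. Nikeghbali, The distribution of eigenvalues of randomized permutation matrices, Ann. Inst. Fourier 63 (2013).
\bibitem{NV} J. Najnudel, B. Vir\'ag, The bead process for beta ensembles, arXiv:1904.00848.
\bibitem{PS} N. Pillai, A. Smith, Kac's walk on rotation matrices mixes in $n^2\log n$ steps, arXiv:2604.23828.
\bibitem{PSV} N. Pillai, A. Smith, V. Vaikuntanathan, On the pseudo-mixing of Kac's walk, arXiv:2608.17374.
\bibitem{Pisier} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, S\'eminaire d'Analyse Fonctionnelle, \'Ecole Polytechnique, 1980--81.
\bibitem{Porod} U. Porod, The cut-off phenomenon for random reflections, Ann. Probab. 24 (1996).
\bibitem{Ros} J. Rosenthal, Random rotations: characters and random walks on $SO(N)$, Ann. Probab. 22 (1994).
\bibitem{Schramm} O. Schramm, Compositions of random transpositions, Israel J. Math. 147 (2005).
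\bibitem{Simon} B. Simon, Orthogonal Polynomials on the Unit Circle, Part 1, AMS, 2005.
\bibitem{Tropp} J. Tropp, User-friendly tail bounds for matrix martingales, Caltech ACM Report 2011-01.
\end{thebibliography}

\end{document}
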